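\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{conj}[theo]{Conjecture}
\newcommand{\theoremname}{Theorem}
\newtheorem*{namedtheorem}{\theoremname}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{remark}
\newtheorem{ex}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\one}{\mathbf 1}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Aut}{\operatorname{Aut}}
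\newcommand{\CT}{\operatorname{CT}}
\newcommand{\ang}[1]{\langle #1\rangle}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Refined invariants of the plane in large degree and any genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The known asymptotic formulas for tropical refined invariants describe their extreme coefficients, which carry a negligible part of the count of curves. We determine the bulk of the coefficients for the projective plane. In any fixed genus, after rescaling by the degree, they converge to an explicit non-Gaussian density. This density is logistic in genus $0$, and the densities of all genera are governed by a nonlocal deformation of the first Painlevé equation.

We also find the exact asymptotics of Göttsche-Schroeter invariants at $q=-1$, for any fixed genus and number of pairs. This includes Welschinger invariants and their tropical analogues in positive genus. The critical exponents differ from those of complex curves, and the constants are Wright's constants from the enumeration of graphs.
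\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Counting curves of large degree}

Let $N_g(d)$ be the number of irreducible complex plane curves of degree $d$ and genus $g$ through
\[ n=3d-1+g \]
general points. Di Francesco and Itzykson \cite{DFI} predicted that for fixed $g$
\begin{equation}\label{eq-DFI}
N_g(d)\sim C_g\, n!\, e^{-dx_0}\,d^{(5g-7)/2},
\end{equation}
with $x_0$ independent of $g$. Tian and Wei proved this for $g\leq1$ \cite{TW}, and Guo, Tian and Xu recently proved it for all $g$ \cite{GTX}.

The real counterparts of $N_0(d)$ are the Welschinger invariants \cite{Wel}. In positive genus one has the tropical Welschinger invariants, which are signed counts of real curves through points close to the tropical limit \cite{Mik,IKS09}. Itenberg, Kharlamov and Shustin showed that the purely real Welschinger invariant has logarithm $3d\log d+O(d)$, as does $N_0(d)$ \cite{IKS04}. This precision does not distinguish the real count from the complex one.

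\subsection{Refined invariants}

The Block-Göttsche invariant \cite{BG,IM} is a symmetric Laurent polynomial
\[ G_g(d)(q)=\sum_k c_g(d,k)\,q^k \]
of degree $\binom{d-1}{2}-g$. Its values at $q=1$ and $q=-1$ are $N_g(d)$ and the tropical Welschinger invariant. It is the case $s=0$ of the Göttsche-Schroeter invariant $G_g(d,s)$, introduced in \cite{GS} for $g=0$, and extended to any genus by Mével \cite{Mev} and by Shustin and Sinichkin \cite{SS}. The integer $G_0(d,s)(-1)$ is the Welschinger invariant for configurations with $s$ conjugate pairs.

The behavior of these polynomials for large $d$ has been studied by Brugallé and Jaramillo-Puentes \cite{BJP} and by Blomme and Mével \cite{BlM}. They describe the coefficients at a bounded distance from the leading one. These grow polynomially in $d$, while the sum of all coefficients grows like $d^{3d}$. We ask what the rest of the polynomial looks like, and what replaces \eqref{eq-DFI} on the real side.

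\subsection{Results of this paper}

Put $\chi(\ell)=\frac\ell2\coth\frac\ell2-1$ and $(f*h)(\ell)=\int_0^\ell f(y)h(\ell-y)\,dy$. Define functions on $(0,\infty)$ by
\begin{equation}\label{eq-V}
V_0=\frac{\ell^{-3/2}}{\sqrt{2\pi}},\qquad
V_g=\frac1{\sqrt{2\pi\ell}}*\Big(\chi V_{g-1}+\frac12\sum_{i=1}^{g-1}V_i*V_{g-i}\Big),
\end{equation}
and set
\[ \Psi_g(\theta)=\frac{\theta^{5(1-g)/2}\,V_g(\theta)}{2\sinh(\theta/2)} .\]
By lemma \ref{lem-Psi}, $\Psi_g$ extends to an even, positive, analytic function on $\R$.

\begin{named}{Theorem \ref{theo-bulk}}
There is a constant $A>0$ such that for any $g\geq0$, locally uniformly in $\theta\in\R$,
\[ G_g(d)(e^{i\theta/d})\sim A^{1-g}\,\Psi_g(\theta)\; n!\,e^{-dx_0}\,d^{(5g-7)/2}. \]
The function $\Psi_g/\Psi_g(0)$ is the Fourier transform of an analytic probability density $f_g$, and
\[ \sum_{k\in\Z}\Big|\frac{c_g(d,k)}{N_g(d)}-\frac1d f_g\Big(\frac kd\Big)\Big|\longrightarrow0 .\]
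Moreover $d\,c_g(d,k)/N_g(d)-f_g(k/d)\to0$ uniformly on $|k|\geq\varepsilon d$, for any $\varepsilon>0$.
\end{named}

Thus a polynomial of degree about $d^2/2$ is concentrated in a window of width of order $d$. In genus $0$ its profile is
\[ f_0(y)=\frac{\pi}{2\cosh^2(\pi y)}. \]
The same shape is known for the crank of partitions \cite{BD}. In higher genus, \eqref{eq-V} is the Borel transform of the analogue of the first Painlevé equation for the intermediate long wave (ILW) equation. This equation also occurs in the study of Masur-Veech volumes \cite{YZZ,GSV}.

For the second result, let $e_g$ be the sum of $1/|\Aut\Gamma|$ over the connected trivalent multigraphs $\Gamma$ of genus $g\geq2$. Set
\[ \omega_0=\frac1{4\sqrt\pi},\qquad \omega_1=\frac14,\qquad \omega_g=\frac{e_g}{\Gamma(3(g-1)/2)}\quad(g\geq2). \]
Up to normalization, these are the constants in Wright's count of connected graphs of genus $g$ \cite{Wri}.

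\begin{named}{Theorem \ref{theo-real}}
There are constants $\rho,\kappa,\sigma>0$ such that for any $g\geq0$ and $s\geq0$,
\[ G_g(d,s)(-1)\sim \omega_g\,\kappa^{g-1}\,(\sigma d)^s\,(n-2s)!\;\rho^{-d}\,d^{(3g-5)/2}. \]
\end{named}

The exponent $(5g-7)/2$ of complex curves is thus replaced by $(3g-5)/2$. The functions $\Psi_g$ connect the two regimes: their values at $0$ give the constants of \eqref{eq-DFI}, and their behavior at infinity gives the $\omega_g$ (proposition \ref{prop-link}).

To prove theorem \ref{theo-bulk} we express the moments of the coefficients as Hodge integrals by Bousseau's correspondence \cite{Bou}. We extend the method of \cite{GTX} to these integrals, and sum the result with Buryak's theorem \cite{Bur}. The proof of theorem \ref{theo-real} is independent and uses only floor diagrams. Its main point is that at $q=-1$ their generating series solves a pendulum equation. Conservation of energy then controls the series up to its radius of convergence.

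We do not obtain a pointwise equivalent of the coefficients with $k=o(d)$, nor the asymptotics at a fixed $q\neq\pm1$. For the latter, see conjecture \ref{conj}.

\section{Floor diagrams and refined invariants}

\subsection{Floor diagrams}

We recall the definitions of \cite{BrM,BJP,Mev} in the case of the plane.

\begin{defi}
A \emph{floor diagram} of degree $d$ and genus $g$ is a connected oriented graph $\D$ without oriented cycles, with first Betti number $g$, with $d$ vertices (the \emph{floors}) and $d$ incoming infinite edges (the \emph{sources}). The edges have positive integer weights, and the sources have weight $1$. At each floor the incoming weight exceeds the outgoing weight by $1$.
\end{defi}

There are $n$ floors and edges in total, and the orientation orders them partially. A \emph{marking} is an increasing bijection from this set to $\{1,\dots,n\}$.

For $1\leq j\leq s$, say that the elements marked $2j-1$ and $2j$ are \emph{paired}. The marking is \emph{compatible} if each pair consists of a floor and an adjacent edge, of two edges entering the same floor, or of two edges leaving the same floor. Put $[w]=(q^{w/2}-q^{-w/2})/(q^{1/2}-q^{-1/2})$. The multiplicity of a compatible marked diagram is the product of
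\begin{itemize}
\item $[w]^2$ for each unpaired edge of weight $w$,
\item $[w](q^2)$ for each edge of weight $w$ paired with a floor,
\item $[w][w'][w+w']/[2]$ for each pair of edges of weights $w$ and $w'$.
\end{itemize}
The invariant $G_g(d,s)$ is the sum of these multiplicities over the isomorphism classes of compatible marked diagrams. By the main theorem of \cite{Mev}, any other choice of $s$ disjoint pairs of consecutive marks gives the same polynomial.

Each product of factors $[w]^2$ is a character of $\mathrm{SL}_2$. Hence $c_g(d,k)$ is a nonnegative and nonincreasing function of $|k|$.

\subsection{Hodge integrals}

Let
\[ L_{g,h}(d)=\int_{[\Mbar_{g+h,n}(\PP^2,d)]^{\mathrm{vir}}}\lambda_h\prod_{i=1}^n\mathrm{ev}_i^*(\pt). \]

\begin{theo}[Bousseau]\label{theo-Bou}
As power series in $u$,
\[ \sum_{h\geq0}(-1)^hL_{g,h}(d)\,u^{2h}=\Big(\frac{\sin(u/2)}{u/2}\Big)^{3d-2+2g}G_g(d)(e^{iu}). \]
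\end{theo}

\begin{proof}
This is \cite[theorem 1.1 and section 5]{Bou} for the invariants relative to a line, with $d$ free transverse contact points. To pass to absolute invariants, degenerate $\PP^2$ to $\PP^2\cup\mathbb F_1$ and keep all the points in $\PP^2$.

Consider a component in $\mathbb F_1$ of genus $g'$ with $l\geq1$ contact points. Its class is $a$ times the positive section plus $b\geq1$ fibers, so its virtual dimension is $g'-1+3a+b+l$. Its insertions have degree at most $g'+l$. Hence $a=0$, $b=l=1$, the contact point is fixed, and $\lambda_{g'}$ is inserted. The trivial normal bundle of the fiber contributes a second factor $\pm\lambda_{g'}$, and $\lambda_{g'}^2=0$ unless $g'=0$. So the degeneration formula identifies the absolute and relative invariants.
\end{proof}

\subsection{Singularity analysis}\label{subsec-transfer}

We use the transfer theorem \cite[chapter VI]{FS} in the following form. Let $F(Q)$ be holomorphic for $|Q|<R$, and put $\xi=\log(R/Q)$. Assume that $F$ extends across the circle $|Q|=R$ away from $R$, and is meromorphic in $\sqrt\xi$ near $R$. If $F\sim\xi^{-\nu}$ up to a holomorphic function of $\xi$, with $\nu\notin\Z_{\leq0}$, then
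\[ [Q^d]F\sim R^{-d}d^{\nu-1}/\Gamma(\nu). \]
Likewise, a bound $O(|\xi|^{-\nu})$ gives $[Q^d]F=O(R^{-d}d^{\nu-1})$.

\section{The bulk of the refined invariants}

\subsection{The critical point of quantum cohomology}

Let $\Phi(x)=\sum_{d\geq1}N_0(d)e^{dx}/(3d-1)!$, which converges for $\operatorname{Re}x\ll0$ \cite{DFI}. Kontsevich's recursion reads
\[ Y\Phi'''=Z,\qquad Y=27+2\Phi'-3\Phi'',\qquad Z=6\Phi-33\Phi'+54\Phi''+(\Phi'')^2 .\]
Let $H$ be the class of a line and $\eta$ the Poincaré pairing. Let $U$ be quantum multiplication by the Euler field at the point $xH+\pt$. It is self-adjoint for $\eta$, and
\[ U\one=3H-\pt,\qquad UH=\mathsf b\one+\Phi''H+3\pt,\qquad U\pt=\mathsf c\one+\mathsf bH, \]
where $\mathsf b=6\Phi''-2\Phi'$ and $\mathsf c=27\Phi''-27\Phi'+6\Phi$. It follows that
\begin{equation}\label{eq-cyclic}
\det(\one,U\one,U^2\one)=Y,\qquad YH=(U^2+9U+\mathsf c-3\mathsf b)\one .
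\end{equation}
The next lemma is due to \cite{TW,GTX}. We include its short proof.

\begin{lem}\label{lem-critical}
The abscissa of convergence $x_0$ of $\Phi$ is finite. Put $\xi=x_0-x$.
\begin{enumerate}
\item If $\operatorname{Re}x\leq x_0$ and $x\notin x_0+2\pi i\Z$, then $\Phi$ is holomorphic near $x$ and $Y(x)\neq0$.
\item Near $x_0$, the functions $\Phi,\Phi',\Phi''$ are holomorphic in $\sqrt\xi$, and $Y$ has a simple zero in this coordinate. One has $\Phi'''\sim A(2\xi)^{-1/2}$ with $A>0$.
\item The eigenvalues of $U$ are distinct whenever $\operatorname{Re}x\leq x_0$.
\end{enumerate}
\end{lem}

\begin{proof}
The series $Z$, $\Phi'''$ and $27-Y$ have positive coefficients. So $Y>0$ and $\Phi''<27$ on $(-\infty,x_0)$. Hence $x_0$ is finite and $\Phi''$ converges at $x_0$. At a boundary point where $Y\neq0$, the differential equation continues $\Phi$ holomorphically. Pringsheim's theorem then gives $Y(x_0)=0$, and the positivity of the coefficients of $27-Y$ gives (1).

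With $y=\Phi''$ as independent variable, the equation becomes
\[ \frac{dx}{dy}=\frac YZ,\qquad \frac{d\Phi}{dy}=\frac{\Phi'Y}Z,\qquad \frac{d\Phi'}{dy}=\frac{yY}Z. \]
This system is regular at $y_0=\Phi''(x_0)$, and $dY/dy=-3$ there. So $\xi\sim3(y_0-y)^2/(2Z(x_0))$, which gives (2) with $A=\sqrt{Z(x_0)/3}$.

For $\operatorname{Re}x\ll0$ the eigenvalues $u_i$ of $U$ are asymptotic to the three cube roots of $27e^x$. They are canonical coordinates, so $du_i/dx$ is the corresponding eigenvalue of multiplication by $H$. By \eqref{eq-cyclic} it equals $(u_i^2+9u_i+\mathsf c-3\mathsf b)/Y$. Therefore
\[ d\log\prod_{i<j}(u_i-u_j)^2=(54+4\Phi'')\frac{dx}Y=(54+4y)\frac{dy}Z .\]
This form has no pole for $\operatorname{Re}x\leq x_0$, which gives (3).
\end{proof}

\subsection{Hodge integrals in large degree}

With the usual notation for integrals of $\psi$ and $\lambda$ classes on moduli spaces of curves, put
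\[ I_{g,h}=\frac{\ang{\tau_0^3\,\tau_2^{3g+2h}\,\lambda_h}_{g+h}}{(3g+2h)!},\qquad \nu=\nu(g,h)=\frac{5g+1}2+2h .\]

\begin{prop}\label{prop-hodge}
For fixed $g,h\geq0$,
\[ \frac{L_{g,h}(d)}{n!}=\Big(\frac{A^{1-g}I_{g,h}}{2^\nu\,\Gamma(\nu)}+o(1)\Big)e^{-dx_0}d^{\nu-4}. \]
\end{prop}

\begin{proof}
Put $G=g+h$. Let $\Lambda_{G,m}\in H^*(\Mbar_{G,m})$ be the Gromov-Witten class at the point $xH+\pt$, with $m$ insertions of $H$. By the divisor equation,
\[ M(x):=\int_{\Mbar_{G,3}}\lambda_h\,\Lambda_{G,3}=\sum_{d\geq1}d^3\,\frac{L_{g,h}(d)}{n!}\,e^{dx}. \]

We apply the Givental-Teleman theorem \cite{Giv,Tel}, written as a graph sum as in \cite[section 2]{PPZ} and \cite[section 1]{GTX}. Let $\epsilon_1,\epsilon_2,\epsilon_3$ be an orthonormal eigenbasis of $U$, and write $\one=\sum p_i\epsilon_i$. The $R$-matrix is determined by $U$ and the grading operator. Its coefficients are holomorphic in $U$ as long as the eigenvalues are distinct. Put $T(z)=z(\one-R(z)^{-1}\one)=\sum_{j\geq2}T_jz^j$.

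The theorem expresses $\Lambda_{G,m}$ as a finite sum over stable graphs. Each vertex $v$, of genus $G_v$ and valence $n_v$, receives a color $i$ and $k_v\geq0$ additional marked points, which are then forgotten. The contributions are:
\begin{itemize}
\item $p_i^{2-2G_v-n_v-k_v}/k_v!$ for the vertex $v$,
\item $\eta(T(\psi),\epsilon_i)$ for each additional point,
\item $\eta(R(\psi)^{-1}H,\epsilon_i)$ for each leg,
\item a polynomial in the $\psi$ classes and the coefficients of $R$ for each edge.
\end{itemize}
On each stratum, $\lambda_h$ restricts to the sum of the products $\prod_v\lambda_{h_v}$ with $\sum h_v=h$.

By \eqref{eq-cyclic}, $Y$ is a nonzero constant times $p_1p_2p_3\prod_{i<j}(u_i-u_j)$. So by lemma \ref{lem-critical} the graph sum continues $M$ holomorphically to all points of $\operatorname{Re}x\leq x_0$ outside $x_0+2\pi i\Z$. Near $x_0$, the $\epsilon_i$, $R$ and $T$ are holomorphic in $\sqrt\xi$. Exactly one $p_i$ vanishes at $x_0$, say $p=p_1$, and its zero is simple. At $x_0$ we have $\eta(\one,\epsilon_1)=0$ and $\eta(\epsilon_1,\epsilon_1)=1$. So $\epsilon_1=\pm H$ modulo $\one$, and we choose the sign so that $\eta(H,\epsilon_1)=1$. Let $\tau$ be the value of $\eta(T_2,\epsilon_1)$ at $x_0$.

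Since $T(\psi)$ is divisible by $\psi^2$, a nonzero term has $k_v\leq3G_v-3+n_v-h_v$. So the pole contributed by $v$ has order at most $5G_v-5+2n_v-h_v$, whatever its color. For a graph with $e$ edges and $m$ legs, these bounds add up to
\[ 5(G-1)+2m-h-e. \]
The leading term therefore comes from the graph with one vertex, of color $1$, and no edge. All additional points carry $\tau\psi^2$ and the legs carry no $\psi$ class. Thus
\[ M=\big(I_{g,h}\,\tau^{3g+2h}+O(\sqrt\xi)\big)\,p^{-2\nu}. \]

The same count with $G=h=0$ and $m=3,4$ gives $\Phi'''\sim p^{-1}$ and $\Phi''''=(\tau+o(1))p^{-3}$. By lemma \ref{lem-critical}, $p\sim\sqrt{2\xi}/A$ and $\tau=A^{-2}$. Hence
\[ M=\big(A^{1-g}I_{g,h}+O(\sqrt\xi)\big)(2\xi)^{-\nu}, \]
and the transfer theorem concludes.
\end{proof}

\subsection{The intermediate long wave equation}

\begin{lem}\label{lem-Psi}
The function $\Psi_g$ extends to an even holomorphic function on $|\operatorname{Im}\theta|<2\pi$. On $\R$ it is positive and decays exponentially.
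\end{lem}

\begin{proof}
Write the convolutions in \eqref{eq-V} as integrals over $[0,1]$. The function $\chi(\ell)/\ell^2$ is even, holomorphic on the strip, and positive and bounded on $\R$. By induction, $\ell^{(3-5g)/2}V_g(\ell)$ is even, holomorphic on the strip, and positive with at most polynomial growth on $\R$.
\end{proof}

\begin{prop}\label{prop-ILW}
Near $\theta=0$ one has
$\displaystyle \Psi_g(\theta)=\sum_{h\geq0}(-1)^h\frac{I_{g,h}}{2^\nu\,\Gamma(\nu)}\,\theta^{2h}$.
\end{prop}

\begin{proof}
We reduce the ILW equation by the string equation, as is done in \cite{YZZ}. Let
\[ \mathcal F=\sum_{g,h}\hbar^g(-\theta^2)^h\Big\langle\lambda_h\exp\sum_it_i\tau_i\Big\rangle_{g+h},\qquad
u=\frac{\sinh(\theta\partial/2)}{\theta\partial/2}\,\partial^2\mathcal F, \]
where $\partial=\partial/\partial t_0$. Buryak's theorem \cite[theorem 1.1]{Bur}, with his parameter $\varepsilon$ equal to $-\theta^2/\hbar$, gives
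\[ \partial u/\partial t_1=u\,\partial u+\hbar\,\theta^{-2}\chi(\theta\partial)\,\partial u .\]

Set $t_2=1$ and $t_i=0$ for $i\neq0,2$, and put $\xi=\frac12-t_0$. Let $J_m$ be the value at $t_0=0$ of the coefficient of $\hbar^g(-\theta^2)^h$ in $\partial^m\mathcal F$, so that $J_3=I_{g,h}$. The string and dilaton equations give $J_{m+1}=(5g+4h+2m-5)J_m$ for $m\geq3$, and also for $m=2$ if $g+h>0$. Hence
\begin{equation}\label{eq-third}
\partial^3\mathcal F=\sum_{g,h}\hbar^g(-\theta^2)^hI_{g,h}(2\xi)^{-\nu}.
\end{equation}
Moreover the coefficient of $\hbar^g\theta^{2h}$ in $w=u-1$ is a multiple of $\xi^{1-\nu}$, and for $g=h=0$ it is $-\sqrt{2\xi}$.

On this locus the string equation gives $\partial u=1+\partial u/\partial t_1$. Substituting Buryak's equation and integrating once, we get
\begin{equation}\label{eq-PI}
\tfrac12w^2+\hbar\,\theta^{-2}\chi(\theta\partial)\,w=\xi .
\end{equation}
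There is no constant of integration, since the coefficient of $\hbar^g\theta^{2h}$ has degree $1-\frac52g-2h\neq0$ in $\xi$.

Set $\theta=1$ and write $w=\sum\hbar^gw_g$. Then $w_0=-\sqrt{2\xi}$ and
\[ w_g=(2\xi)^{-1/2}\Big(\chi(\partial)w_{g-1}+\frac12\sum_{i=1}^{g-1}w_iw_{g-i}\Big). \]
The formal Borel transform $\xi^{-a}\mapsto\ell^{a-1}/\Gamma(a)$ turns $\partial$ into multiplication by $\ell$, and products of negative powers of $\xi$ into convolutions. It sends $w_0$ to $V_0$, hence $w_g$ to the expansion of $V_g$ at $0$. So it sends the coefficient of $\hbar^g$ in $\partial^3\mathcal F$ to $\ell^2V_g(\ell)/(2\sinh(\ell/2))$. Comparing with \eqref{eq-third} gives the result.
\end{proof}

\subsection{The limit law}

\begin{theo}\label{theo-bulk}
For any $g\geq0$, locally uniformly in $\theta\in\R$,
\[ G_g(d)(e^{i\theta/d})\sim A^{1-g}\,\Psi_g(\theta)\; n!\,e^{-dx_0}\,d^{(5g-7)/2}. \]
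The function $\Psi_g/\Psi_g(0)$ is the Fourier transform of an analytic probability density $f_g$. One has $\sum_k|c_g(d,k)/N_g(d)-f_g(k/d)/d|\to0$. For any $\varepsilon>0$ one has $d\,c_g(d,k)/N_g(d)-f_g(k/d)\to0$ uniformly on $|k|\geq\varepsilon d$.
\end{theo}

\begin{proof}
Put $u=\theta/d$ in theorem \ref{theo-Bou}. The factor $(\sin(u/2)/(u/2))^{3d-2+2g}$ tends to $1$ coefficientwise in $\theta$. By propositions \ref{prop-hodge} and \ref{prop-ILW},
\[ \frac{G_g(d)(e^{i\theta/d})}{n!\,e^{-dx_0}d^{(5g-7)/2}}\longrightarrow A^{1-g}\Psi_g(\theta) \]
coefficientwise in $\theta$.

Let $\mu_d$ be the probability measure with mass $c_g(d,k)/N_g(d)$ at $k/d$. We have shown that all its moments converge. By lemma \ref{lem-Psi}, the exponential generating series of their limits has a positive radius of convergence. So $\mu_d$ converges weakly to a measure whose characteristic function is analytic on $\R$, hence equal to $\Psi_g/\Psi_g(0)$. The characteristic functions then converge locally uniformly, which is the first assertion. Since $\Psi_g$ decays exponentially, the limit has a bounded analytic density $f_g$.

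Consider the step function equal to $d\,c_g(d,k)/N_g(d)$ on the interval of length $1/d$ centered at $k/d$. It is nonincreasing on $[0,\infty)$, and its integral over any interval tends to that of $f_g$. Its value at $y>0$ lies between its averages over $[y,y+\delta]$ and $[y-\delta,y]$. So it converges to $f_g$ on $(0,\infty)$. By monotonicity and the continuity of $f_g$, the convergence is uniform on $[\varepsilon,\infty)$.

This shows that the sum over $\varepsilon d\leq|k|\leq d/\varepsilon$ tends to $0$. The upper limit of the remaining sum is at most twice the mass of $f_g$ outside $\varepsilon\leq|y|\leq1/\varepsilon$, which tends to $0$ with $\varepsilon$.
\end{proof}

\section{The invariants at $q=-1$}

The notation of this section is independent of the previous one.

\subsection{Generating series of floor diagrams}

Let
\[ F_g(Q)=\sum_{d\geq1}G_g(d)(-1)\,\frac{Q^d}{n!}. \]
At $q=-1$, the factor $[w]^2$ is $1$ for odd $w$ and $0$ for even $w$. Floor diagrams are known to be Feynman graphs \cite{CP,BGF}. We use a version of this fact with a continuous time.

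The number of markings of $\D$ up to isomorphism is $n!/|\Aut\D|$ times the volume of the set of increasing maps from $\D$ to $[0,1]$. Fix the times $t_v$ of the floors. A source entering $v$ then contributes $t_v$ to this volume, and an edge from $v'$ to $v$ contributes $(t_v-t_{v'})_+$. The condition on the weights at $v$ is imposed by taking the constant term $\CT$ in a variable $z_v$.

Accordingly, put $k_w(t,t')=(t-t')_+$ for $w>0$ and $k_w(t,t')=(t'-t)_+$ for $w<0$, and let
\[ a^\circ(t,z)=Qz^{-1}e^{tz},\qquad \Pi(t,z;t',z')=\sum_{w\text{ odd}}k_w(t,t')(z/z')^w .\]
For a multigraph $\Gamma$, a function $a$ and a symmetric kernel $C$, define
\[ \mathcal A_\Gamma(a,C)=\int_{[0,1]^{V(\Gamma)}}\CT\prod_va(t_v,z_v)\prod_{vv'\in E(\Gamma)}C(t_v,z_v;t_{v'},z_{v'})\,dt .\]
Then $F_g$ is the sum of $\mathcal A_\Gamma(a^\circ,\Pi)/|\Aut\Gamma|$ over the connected multigraphs of genus $g$. Automorphisms act on half-edges.

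For $f=\sum f_w(t)z^w$, let $Pf=\sum_{w\text{ odd}}z^w\int_0^1k_w(t,t')f_w(t')\,dt'$. The series $\varphi(t,z)$ of trees hanging from an edge is the formal solution of
\begin{equation}\label{eq-tree}
\varphi=Pa,\qquad a=a^\circ e^{\varphi}.
\end{equation}
Its coefficients are nonnegative polynomial functions of $t\in[0,1]$. Put
\[ Kf=P(af),\qquad C=\Pi+K\Pi+K^2\Pi+\cdots, \]
where $K$ acts on the variables $(t,z)$. As in \cite{Wri}, we remove the hanging trees and then the bivalent vertices. This gives
\begin{equation}\label{eq-core}
\begin{gathered}
Q\partial_QF_0=\int_0^1\CT a\,dt,\qquad Q\partial_QF_1=\frac12\int_0^1\CT\big((Q\partial_Qa)\,C(t,z;t,z)\big)\,dt,\\
F_g=\sum_\Gamma\frac{\mathcal A_\Gamma(a,C)}{|\Aut\Gamma|}\qquad(g\geq2).
\end{gathered}
\end{equation}
The last sum is finite. It runs over the connected multigraphs of genus $g$ with all valences at least $3$.

Let $r:[0,1]\to(0,\infty)$ be continuous, with $r(t)e^{ct}$ nonincreasing for some $c>0$. Let $\B_r$ be the Banach algebra of series $f=\sum_{w\in\Z}f_w(t)z^w$ with continuous coefficients and
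\[ \|f\|=\sum_w\sup_t|f_w(t)|\,r(t)^w<\infty .\]
One has
\begin{equation}\label{eq-kernel}
k_w(t,t')\,\big(r(t)/r(t')\big)^w\leq|t-t'|\,e^{-c|w||t-t'|}.
\end{equation}
So $P$ acts on the coefficient of $z^w$ as a compact operator of norm at most $(cw)^{-2}$. Hence $P$ is compact on $\B_r$.

\subsection{The pendulum equation}

We now show that $\varphi$ converges in some $\B_r$ up to and including its radius of convergence.

Let $\varphi^+$ and $\varphi^-$ be the parts of $\varphi$ with positive and negative powers of $z$. Put
\[ u=tz+\varphi,\qquad \alpha=z+\partial_t\varphi^+,\qquad\beta=-\partial_t\varphi^- .\]
These series have nonnegative coefficients, and $\partial_tu=\alpha-\beta$. The series $\varphi^+$ and $\partial_t\varphi^+$ vanish at $t=0$, while $\varphi^-$ and $\beta$ vanish at $t=1$. Since $u$ is odd in $z$, equation \eqref{eq-tree} gives
\begin{equation}\label{eq-pendulum}
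\partial_t^2u=Qz^{-1}\cosh u .
\end{equation}
Hence $\frac12(\partial_tu)^2-Qz^{-1}\sinh u$ does not depend on $t$. At $t=1$ it contains no negative power of $z$. At $t=0$ it equals $z^2/2-E$ up to negative powers of $z$, where $E=-\varphi_{-1}'(0)$. Therefore
\begin{equation}\label{eq-energy}
\tfrac12(\alpha-\beta)^2-Qz^{-1}\sinh u=\tfrac12z^2-E .
\end{equation}

For real $Q,z>0$, we regard $\varphi^\pm,u,\alpha,\beta$ as functions with values in $[0,\infty]$. Then $\varphi^+$ and $\alpha$ are nondecreasing in $t$ and $z$, while $\varphi^-$ and $\beta$ are nonincreasing in both. The functions $\varphi^\pm$ are convex in $t$, so $\varphi^+\leq\alpha$ and $\varphi^-\leq\beta$.

\begin{defi}
For $Q>0$, let $\Omega$ be the set of $(t,z)\in[0,1]\times(0,\infty)$ where $\alpha$ and $\beta$ are finite. We call $Q$ \emph{admissible} if the fiber $\Omega_t$ is nonempty for every $t\in[0,1]$.
\end{defi}

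\begin{lem}\label{lem-Omega}
\begin{enumerate}
\item If $(t_0,z)\in\Omega$, then $u(\cdot,z)$ solves \eqref{eq-pendulum} on $\{t:(t,z)\in\Omega\}$. This set is the maximal interval of existence of the solution in $[0,1]$.
\item If $Q$ is admissible, then $\Omega$ is open in $[0,1]\times(0,\infty)$.
\item $Q$ is admissible if and only if the series $\varphi$ converges absolutely at $Q$ in some $\B_r$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The set is an interval by monotonicity, and \eqref{eq-pendulum} holds on it by monotone convergence. For $t\geq t_0$, the functions $\varphi^-$ and $\beta$ are bounded. Any truncation $f$ of $\varphi^+$ in powers of $Q$ satisfies
\[ 0\leq\partial_t^2f\leq Qz^{-1}\exp\big(z+\varphi^-(t_0,z)+f\big), \]
with bounded data at $t_0$. So $\alpha$ remains finite for a short time after $t_0$. Moreover $\partial_t\alpha\leq\partial_t^2u$, so $\alpha$ stays bounded as long as $u$ does. The argument for $t\leq t_0$ is symmetric.

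(2) By (1) and monotonicity, it suffices to show that $\Omega_t$ is open. Let $z\in\Omega_t$. Let $I$ be the set of $t'\in[0,t]$ such that $\alpha(t',z')<\infty$ for some $z'>z$. It is an interval containing $0$. Put $t_1=\sup I$ and choose $z_1\in\Omega_{t_1}$. By (1), $z_1\in\Omega_{t'}$ for all $t'$ near $t_1$.

If $z_1>z$, this forces $t_1=t\in I$. If $z_1\leq z$, there are $t'\in I$ and $z'>z$ with $[z,z']\subset\Omega_{t'}$. The data of \eqref{eq-pendulum} at time $t'$ are continuous on $[z,z']$, and the solution with parameter $z$ exists on $[t',t]$. So do the solutions with nearby parameters, and (1) gives $t\in I$ again. Thus $\Omega_t$ contains a number larger than $z$. Symmetrically, it contains a smaller one.

(3) Let $Q$ be admissible. Since $\Omega$ is open and its fibers are nonempty intervals, it contains the graph of a continuous function $r_0$. By monotonicity it also contains the graph of $r_1(t)=\min_{[0,t]}r_0$. So it contains the graph of $r=r_1e^{-ct}$ for small $c>0$. Cover this graph by finitely many rectangles $[t_1,t_2]\times[z_1,z_2]\subset\Omega$. The sum of the norms of the terms of $\varphi$ is at most the sum over these rectangles of $\varphi^+(t_2,z_2)+\varphi^-(t_1,z_1)$, which is finite.

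Conversely, if $\varphi$ converges in $\B_r$, then $\alpha-z$ and $\beta$ are at most $\|a\|$ on the graph of $r$.
\end{proof}

By the implicit function theorem in $\B_r$, every small $Q$ is admissible. Let $\rho$ be the supremum of the admissible numbers. All $Q\in(0,\rho)$ are admissible.

\begin{lem}\label{lem-closed}
The number $\rho$ is finite and admissible.
\end{lem}

\begin{proof}
\emph{Step 1: the energy is bounded.} Put $\psi=\varphi_{-1}$. The series $\psi(0)=\int\CT(tza)\,dt$ counts diagrams of genus $0$ with a distinguished source. The series $E=\int\CT(za)\,dt$ counts those with a source marked at time $0$. The first mark of a diagram always lies on a source. So if $F_0=\sum f_dQ^d$, then
\[ \psi(0)=\sum d\,f_dQ^d,\qquad E=\sum(3d-1)f_dQ^d. \]
In particular $Q\leq E\leq3\psi(0)$.

Let $Q$ be admissible, so that $E$ is finite. By \eqref{eq-pendulum},
\[ \psi''=Q\CT\cosh u\geq Q\big(1+t^2\psi^2/4\big). \]
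By convexity, $\psi(t)\geq\psi(0)-tE\geq E/6$ for $t\leq1/6$. Hence $E=\int_0^1\psi''\geq c_0QE^2$ for an absolute constant $c_0>0$. So $Q^2\leq QE\leq1/c_0$. This shows that $\rho$ is finite and that $E$ is bounded on $(0,\rho)$. We also get $\psi(t)\geq Q(1-t)^2/2$.

\emph{Step 2: turning points.} Let $\rho/2\leq Q<\rho$ and $t<1$. The continuous function $\alpha-\beta$ tends to $-\infty$ and $+\infty$ at the two ends of the open interval $\Omega_t$. At an end in $(0,\infty)$, this follows from monotone convergence. At the ends $0$ and $\infty$, it follows from $\beta\geq-\psi'(t)/z$ and $\alpha\geq z$.

Choose $z\in\Omega_t$ with $\alpha=\beta$. At this point \eqref{eq-energy} gives $Q\sinh u=z(E-z^2/2)$. Hence
\[ z^2\leq2E,\qquad \frac{Q(1-t)^2}{2z}\leq\frac{\psi(t)}z\leq u\leq\frac{Ez}Q .\]
So $c_1(1-t)\leq z\leq c_2$ and $u(t,z)\leq c_2$, with positive constants independent of $Q$ and $t$.

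\emph{Step 3: the limit.} We have $\partial_tu(t,z)=0$. By \eqref{eq-pendulum} and lemma \ref{lem-Omega}(1), $u(\cdot,z)$ stays below $c_2+1$ on $[t,t']$, where
\[ t'=\min\big(1,\,t+c_3\sqrt{1-t}\big) \]
and $c_3>0$ is independent of $Q$ and $t$. By the convexity of $\varphi^+$,
\[ \beta(t,z)=\alpha(t,z)\leq z+(c_2+1)/(t'-t). \]
Since $\partial_t\alpha\leq\partial_t^2u$, both $\alpha(\cdot,z)$ and $\beta(\cdot,z)$ are bounded on $[t,t']$ independently of $Q$.

Fix $t$, and let $Q\to\rho$ along a sequence for which $z$ converges to some $z_*>0$. By Fatou's lemma, $\alpha$ and $\beta$ are finite on $[t,t']\times\{z_*\}$ for $Q=\rho$. As $t'=1$ when $t$ is close to $1$, all the fibers of $\Omega$ are nonempty.
\end{proof}

\subsection{The singularity}

Fix $\B=\B_r$ in which $\varphi$ converges absolutely at $Q=\rho$. By lemma \ref{lem-Omega}(3), its radius of convergence in $\B$ is $\rho$. For $|Q|\leq\rho$, the operator $K=K_Q$ is compact and depends continuously on $Q$. Since $k_w(t,t')=k_{-w}(t',t)$, it is symmetric for the bilinear form
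\[ \ang{f,h}_Q=\int_0^1\CT(afh)\,dt .\]
We write $\ang{\cdot,\cdot}$ when $Q=\rho$. Inequalities and absolute values in $\B$ are taken coefficientwise.

The series $a$ dominates $Qz^{-1}\exp(tz+Q(1-t)^2/(2z))$. This gives the following property.
\begin{itemize}
\item[$(\star)$] For all $w\in\Z$ and $0<t<1$, the coefficient of $Q^d$ in $a_w(t)$ is positive for all large $d$.
\end{itemize}

\begin{lem}\label{lem-spectrum}
The number $1$ is an algebraically simple eigenvalue of $K_\rho$, with an eigenvector $v\geq0$. It is not an eigenvalue of $K_Q$ if $|Q|\leq\rho$ and $Q\neq\rho$.
\end{lem}

\begin{proof}
Let $0<Q<\rho$. If the spectral radius $\lambda$ of $K_Q$ is positive, the Krein-Rutman theorem gives an eigenvector $f\geq0$ for $\lambda$. Differentiating \eqref{eq-tree} gives $Q\partial_Q\varphi=\varphi+K_Q(Q\partial_Q\varphi)$. So
\[ (1-\lambda)\ang{f,Q\partial_Q\varphi}_Q=\ang{f,\varphi}_Q>0, \]
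and $\lambda<1$. The spectral radius is continuous on compact operators, so that of $K_\rho$ is at most $1$. If it were smaller, the implicit function theorem would continue $\varphi$ holomorphically at $\rho$. This contradicts Pringsheim's theorem, whose usual proof applies in $\B$ because the norm is monotone. So the spectral radius is $1$, and there is a nonzero $v\geq0$ with $K_\rho v=v$.

By $(\star)$, one has $\ang{v,f}>0$ for every nonzero $f\geq0$, and all odd coefficients of $K_\rho^2f$ are positive on $(0,1)$. Let $f$ be real with $K_\rho f=f$. Then $K_\rho|f|-|f|$ is nonnegative and orthogonal to $v$, so it vanishes. The positive and negative parts of $f$ are thus fixed by $K_\rho$, and one of them must be zero. So no nonzero fixed vector is orthogonal to $v$, and the eigenspace is a line. There is no Jordan block, because $\ang{v,v}>0$.

Finally let $|Q|\leq\rho$ with $Q\neq\rho$. By $(\star)$, $|a_w(t)|$ is strictly smaller at $Q$ than at $\rho$, for all $w$ and $0<t<1$. A nonzero $f$ with $K_Qf=f$ would satisfy $\ang{v,|f|}<\ang{v,K_\rho|f|}=\ang{v,|f|}$, which is impossible.
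\end{proof}

Normalize $v$ by $\ang{v,v}=1$. For a monomial $m=t^jz^w$ with $w\geq1$, define the positive numbers
\[ b=\ang{v,1},\qquad\gamma=\ang{v,v^2},\qquad \kappa=\sqrt{\gamma/(8b^3)},\qquad\sigma(m)=\ang{v,m}/b .\]
Given such monomials $m_1,\dots,m_k$, multiply $a^\circ$ by $\exp(\sum p_im_i)$ in the definition of $F_g$, and put
\[ F_g[m_1,\dots,m_k]=\partial_{p_1}\cdots\partial_{p_k}F_g\big|_{p=0} .\]
Formulas \eqref{eq-tree} and \eqref{eq-core} still hold with these parameters. In \eqref{eq-core} one may replace $Q\partial_Q$ by $\partial_{p_i}$. Put $\xi=\log(\rho/Q)$.

\begin{prop}\label{prop-sing}
For all $g,k\geq0$,
\[ [Q^d]\,F_g[m_1,\dots,m_k]\sim\omega_g\,\kappa^{g-1}\sigma(m_1)\cdots\sigma(m_k)\;\rho^{-d}d^{\,k+(3g-5)/2}. \]
If $k\geq1$, the series has the continuation required in section \ref{subsec-transfer}. It is $O(|\xi|^{-k-3(g-1)/2})$ unless $(g,k)=(0,1)$, in which case it is a constant plus $O(|\xi|^{1/2})$.
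\end{prop}

\begin{proof}
\emph{Step 1: the trees.} By lemma \ref{lem-spectrum}, $\varphi$ and $(1-K)^{-1}$ are holomorphic in $(Q,p)$ near every point with $p=0$, $|Q|\leq\rho$ and $Q\neq\rho$.

Near $(\rho,0)$, write $\varphi=\varphi|_{Q=\rho,\,p=0}+xv+h$ with $\ang{v,h}=0$. Put $\delta=xv+h-\xi+\sum p_im_i$. Then \eqref{eq-tree} becomes
\[ xv+h=K_\rho(e^\delta-1). \]
The component of this equation orthogonal to $v$ determines $h$ as a holomorphic function of $(x,\xi,p)$, of size $O(|x|^2+|\xi|+|p|)$. Its component along $v$ is
\[ b\,\xi=\tfrac12\gamma x^2+\sum_i\ang{v,m_i}\,p_i+\cdots, \]
where the omitted terms have weight at least $3$ if $x$ has weight $1$ and $\xi,p_i$ have weight $2$. Hence $x$ is a holomorphic function of $p$ and $X=\sqrt{\xi-\xi_0(p)}$, where
\[ \xi_0(p)=\sum_i\sigma(m_i)\,p_i+O(|p|^2). \]
At $p=0$ we have $x\sim-\sqrt{2b\xi/\gamma}$. The sign is fixed by the growth of $\varphi$ with $Q$.

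\emph{Step 2: the kernel $C$.} At $p=0$, the eigenvalue $\lambda$ of $K$ close to $1$ is $1+\gamma x+O(x^2)$, by first order perturbation. On $X=0$ the derivative $\partial_X\varphi$ is a nonzero fixed vector of $K$, so $\lambda=1$ there. Thus $(1-K)^{-1}$ has a simple pole along $X=0$. At $p=0$,
\[ (1-K)^{-1}=\frac{\ang{v,\cdot}\,v}{\sqrt{2b\gamma\xi}}+O(1). \]

Equip kernels with the norm
\[ \sup_{t,t'}\sum_{w,w'}|C_{w,w'}(t,t')|\,r(t)^wr(t')^{w'}. \]
Each $\mathcal A_\Gamma$ is a continuous polynomial in $a\in\B$ and in $C$, including when $\Gamma$ has loops. By \eqref{eq-kernel}, $\Pi$ has norm at most $2/c$.

Fix $t'$ and $w'$, and let $f\in\B$ be the coefficient of $(z')^{w'}$ in $\Pi$. We have $\|Kf\|\leq\|a\|\sum_w\int_0^1|f_w|\,r^w\,dt$. So \eqref{eq-kernel} gives $\|Kf\|\,r(t')^{w'}\leq\|a\|(cw')^{-2}$, which is summable in $w'$. Therefore $C=\Pi+(1-K)^{-1}K\Pi$ has finite norm and is holomorphic wherever $(1-K)^{-1}$ is. It has a simple pole along $X=0$. Since $\ang{v,K_\rho f}=\ang{v,f}=v_{w'}(t')$, we get at $p=0$
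\[ C=\frac{v(t,z)\,v(t',z')}{\sqrt{2b\gamma\xi}}+O(1). \]

\emph{Step 3: the graphs.} A graph in \eqref{eq-core} has at most $3g-3$ edges, with equality exactly when it is trivalent. It then has $2g-2$ vertices, and each contributes $\gamma$ to the leading term. At $p=0$ we obtain
\[ Q\partial_QF_0=\text{const}-\frac{\sqrt\xi}{2\kappa}+O(\xi),\qquad Q\partial_QF_1\sim\frac1{4\xi},\qquad F_g\sim e_g\,\kappa^{g-1}\xi^{-3(g-1)/2}\quad(g\geq2). \]
All the right-hand sides in \eqref{eq-core} are meromorphic in $(X,p)$, with poles only along $X=0$. On their leading singular terms, $\partial_{p_i}$ acts as $-\sigma(m_i)\partial_\xi=\sigma(m_i)\,Q\partial_Q$. The same holds for the first derivatives of $F_0$ and $F_1$, by \eqref{eq-core} with $\partial_{p_i}$ in place of $Q\partial_Q$. This gives the stated bounds, and the transfer theorem gives the coefficients.
\end{proof}

\subsection{Adding the pairs}

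Put $\sigma=\sigma(z^2)$.

\begin{theo}\label{theo-real}
For any $g\geq0$ and $s\geq0$,
\[ G_g(d,s)(-1)\sim \omega_g\,\kappa^{g-1}\,(\sigma d)^s\,(n-2s)!\;\rho^{-d}\,d^{(3g-5)/2}. \]
\end{theo}

\begin{proof}
For $s=0$ this is proposition \ref{prop-sing}. Let $s\geq1$ and $d>2s$. Call an element of a compatible marked diagram \emph{early} if its mark is at most $2s$, and \emph{late} otherwise.

The \emph{germ} of the diagram consists of the early elements and the edges leaving early floors, detached from the late floors. We make one exception. If two paired edges have no early floor in common, they must enter the same late floor, and we keep their ends joined. The free ends of the germ are its \emph{legs}. All weights in the germ are at most $2s$, so there are finitely many germs.

Attaching a leg of total weight $w$ to a late floor multiplies the factor of this floor by $z^w$ if the leg is early, and by $tz^w$ if it is late. We apply the volume computation to the $n-2s$ late elements. It shows that $G_g(d,s)(-1)/(n-2s)!$ is the coefficient of $Q^d$ in a fixed finite linear combination of products
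\[ Q^{d_0}\prod_jF_{g_j}[m_{j,1},\dots,m_{j,k_j}] .\]
Here $d_0$ is the number of early floors, and $j$ runs over the components of the complement of the germ. The component $j$ has genus $g_j$ and receives $k_j\geq1$ legs.

Let $l$ be the number of components of the germ. Each of them contains a pair, so $l\leq s$. The diagram is connected of genus $g$, so
\[ \sum_j(g_j-1+k_j)\leq g-1+l .\]
Call $j$ \emph{essential} if $(g_j,k_j)\neq(0,1)$. The other indices contribute $0$ to this sum.

Suppose that some index is essential. By connectedness, each component of the germ is then attached to an essential component. So the sum of the $k_j$ over essential $j$ is at least $l$, and
\[ \sum_{j\text{ essential}}\Big(k_j+\tfrac32(g_j-1)\Big)\leq\tfrac32(g-1+l)-\tfrac12l=l+\tfrac32(g-1). \]
By proposition \ref{prop-sing}, the product contributes $O(\rho^{-d}d^{\,l+(3g-5)/2})$. If no index is essential, then $l=1$ and the product is a constant plus $O(|\xi|^{1/2})$. It contributes $O(\rho^{-d}d^{-3/2})$, which satisfies the same bound.

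So only the germs with $l=s$ matter. Each of their components contains exactly one pair. If this pair contains a floor, then that floor receives a single source and has no outgoing edge, which forces $d=1$. Hence each pair consists of two sources entering the same late floor. This germ is unique and has multiplicity $1$. It contributes $F_g[z^2,\dots,z^2]$, with $s$ insertions, and proposition \ref{prop-sing} concludes.
\end{proof}

\section{Examples and a conjecture}

\subsection{Low genus}

\begin{ex}
In genus $0$ one has $\Psi_0(\theta)/\Psi_0(0)=(\theta/2)/\sinh(\theta/2)$. So if $k/d\to y\neq0$, then
\[ c_0(d,k)\sim\frac{\pi\,N_0(d)}{2d\cosh^2(\pi y)} .\]
The limit law has variance $1/12$. This can be checked directly. Expressing $\lambda_1$ by the boundary in genus $1$ gives $L_{0,1}(d)=d^2N_0(d)/24$. Theorem \ref{theo-Bou} then gives
\[ \sum_kk^2c_0(d,k)=\frac{(d-1)(d-2)}{12}N_0(d). \]
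For $G_0(4)=q^3+13q^2+94q+404+\cdots$, both sides equal $310$.
\end{ex}

\begin{ex}
In genus $1$,
\[ \Psi_1(\theta)=\frac1{4\pi\sinh(\theta/2)}\int_0^\theta\frac{\frac\ell2\coth\frac\ell2-1}{\ell^{3/2}\sqrt{\theta-\ell}}\,d\ell=\frac1{48}\Big(1-\frac5{96}\theta^2+\cdots\Big). \]
The value $1/48$ is the constant found in \cite{TW}. The limit law has variance $5/48$.
\end{ex}

\begin{ex}
One has $e_2=5/24$ and $e_3=5/16$, so $\omega_2=5/(12\sqrt\pi)$ and $\omega_3=5/32$. The constants $\rho$ and $\kappa$ cancel from suitable ratios. For instance,
\[ \frac{G_0(d)(-1)\;G_2(d)(-1)}{G_1(d)(-1)^2}\longrightarrow\frac5{3\pi}. \]
\end{ex}

\subsection{From complex to real curves}

At $\theta=0$, equation \eqref{eq-PI} is the first Painlevé equation $\frac12w^2+\frac\hbar{12}w''=\xi$. The opposite limit gives the constants of theorem \ref{theo-real}.

\begin{prop}\label{prop-link}
As $\ell\to\infty$, one has $V_g(\ell)\sim\omega_g\,(\ell/2)^{3(g-1)/2}$.
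\end{prop}

\begin{proof}
Replace $\chi$ by $\ell/2$ in \eqref{eq-V}. The solutions become monomials of degree $3(g-1)/2$. Since $0\leq\chi\leq\ell/2$ and $\chi\sim\ell/2$, induction and dominated convergence show that they are equivalent to the $V_g$.

These monomials are the Borel transforms of the coefficients of the solution $w=-\sqrt{2\xi}+O(\hbar)$ of the Riccati equation $w^2-\hbar\,\partial_\xi w=2\xi$. This solution is $-\hbar\,\partial_\xi\log\mathcal Z$, where $\mathcal Z$ is the formal expansion of the Airy integral $\int e^{(x^3/6-\xi x)/\hbar}dx$ at the critical point $-\sqrt{2\xi}$. Up to a constant, its expansion in connected trivalent graphs is
\[ \log\mathcal Z=\frac{(2\xi)^{3/2}}{3\hbar}-\frac14\log\xi+\sum_{g\geq2}e_g\,\hbar^{g-1}(2\xi)^{-3(g-1)/2}. \]
Differentiating and taking the Borel transform gives the result.
\end{proof}

So the dependence on the genus found at $q=-1$ already appears at $q=e^{i\theta/d}$ when $\theta$ is large. This suggests that $q=1$ is the only exceptional point of the unit circle.

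\begin{conj}\label{conj}
For $|q|=1$ and $q\neq1$, there are $\rho(q),\kappa(q)>0$ such that for any $g\geq0$,
\[ G_g(d)(q)\sim\omega_g\,\kappa(q)^{g-1}\,n!\;\rho(q)^{-d}\,d^{(3g-5)/2}. \]
\end{conj}

For such $q$ the factors $[w]^2$ are nonnegative and bounded, so $P$ is still compact. The missing step is lemma \ref{lem-closed}. The pendulum is replaced by a Toda lattice, and we have no substitute for the identity \eqref{eq-energy}.

\begin{thebibliography}{GTX26}

\bibitem[BD16]{BD} K. Bringmann and J. Dousse. On Dyson's crank conjecture and the uniform asymptotic behavior of certain inverse theta functions. \emph{Trans. Amer. Math. Soc.} 368, 2016.

\bibitem[BG16a]{BG} F. Block and L. Göttsche. Refined curve counting with tropical geometry. \emph{Compos. Math.} 152, 2016.

\bibitem[BG16b]{BGF} F. Block and L. Göttsche. Fock spaces and refined Severi degrees. \emph{Int. Math. Res. Not.}, 2016.

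\bibitem[BJP22]{BJP} E. Brugallé and A. Jaramillo-Puentes. Polynomiality properties of tropical refined invariants. \emph{Combinatorial Theory} 2, 2022.

\bibitem[BM08]{BrM} E. Brugallé and G. Mikhalkin. Floor decompositions of tropical curves: the planar case. \emph{Proceedings of the 15th Gökova Geometry-Topology Conference}, 2008.

\bibitem[BM24]{BlM} T. Blomme and G. Mével. Asymptotic computations of tropical refined invariants in genus 0 and 1. arXiv:2403.17474.

\bibitem[Bou21]{Bou} P. Bousseau. Refined floor diagrams from higher genera and lambda classes. \emph{Selecta Math.} 27, 2021.

\bibitem[Bur15]{Bur} A. Buryak. Dubrovin-Zhang hierarchy for the Hodge integrals. \emph{Commun. Number Theory Phys.} 9, 2015.

\bibitem[DFI95]{DFI} P. Di Francesco and C. Itzykson. Quantum intersection rings. In \emph{The Moduli Space of Curves}, Birkhäuser, 1995.

\bibitem[FS09]{FS} P. Flajolet and R. Sedgewick. \emph{Analytic Combinatorics}. Cambridge University Press, 2009.

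\bibitem[Giv01]{Giv} A. Givental. Gromov-Witten invariants and quantization of quadratic Hamiltonians. \emph{Mosc. Math. J.} 1, 2001.

\bibitem[GS19]{GS} L. Göttsche and F. Schroeter. Refined broccoli invariants. \emph{J. Algebraic Geom.} 28, 2019.

\bibitem[GSV24]{GSV} J. Gibbons, A. Stokes and A. P. Veselov. Delay Painlevé-I equation, associated polynomials and Masur-Veech volumes. arXiv:2401.08343.

\bibitem[GTX26]{GTX} S. Guo, G. Tian and T. Xu. All-genus large-degree asymptotics for Gromov-Witten invariants of the projective plane. arXiv:2608.18883.

\bibitem[IKS04]{IKS04} I. Itenberg, V. Kharlamov and E. Shustin. Logarithmic equivalence of Welschinger and Gromov-Witten invariants. \emph{Russian Math. Surveys} 59, 2004.

\bibitem[IKS09]{IKS09} I. Itenberg, V. Kharlamov and E. Shustin. A Caporaso-Harris type formula for Welschinger invariants of real toric Del Pezzo surfaces. \emph{Comment. Math. Helv.} 84, 2009.

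\bibitem[IM13]{IM} I. Itenberg and G. Mikhalkin. On Block-Göttsche multiplicities for planar tropical curves. \emph{Int. Math. Res. Not.}, 2013.

\bibitem[Mév24]{Mev} G. Mével. Combinatorial Göttsche-Schroeter invariants in any genus. arXiv preprint, November 2024.

\bibitem[Mik05]{Mik} G. Mikhalkin. Enumerative tropical algebraic geometry in $\R^2$. \emph{J. Amer. Math. Soc.} 18, 2005.

\bibitem[PPZ15]{PPZ} R. Pandharipande, A. Pixton and D. Zvonkine. Relations on $\Mbar_{g,n}$ via 3-spin structures. \emph{J. Amer. Math. Soc.} 28, 2015.

\bibitem[SS24]{SS} E. Shustin and U. Sinichkin. Refined tropical invariants and characteristic numbers. arXiv:2408.08420.

\bibitem[Tel12]{Tel} C. Teleman. The structure of 2D semi-simple field theories. \emph{Invent. Math.} 188, 2012.

\bibitem[TW16]{TW} G. Tian and D. Wei. Asymptotics of enumerative invariants in $\mathbb{C}P^2$. arXiv:1609.06425.

\bibitem[Wel05]{Wel} J.-Y. Welschinger. Invariants of real symplectic 4-manifolds and lower bounds in real enumerative geometry. \emph{Invent. Math.} 162, 2005.

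\bibitem[Wri77]{Wri} E. M. Wright. The number of connected sparsely edged graphs. \emph{J. Graph Theory} 1, 1977.

\bibitem[YZZ20]{YZZ} D. Yang, D. Zagier and Y. Zhang. Masur-Veech volumes of quadratic differentials and their asymptotics. \emph{J. Geom. Phys.} 158, 2020.

\end{thebibliography}

\end{document}
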